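# Nekhoroshev exponents beyond the product of the steepness indices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guzzo, Chierchia and Benettin proved Nekhoroshev's theorem with the stability exponent $1/(2n\alpha_1\cdots\alpha_{n-2})$ and conjectured that it is optimal. We show that it can be improved for every steep Hamiltonian that is not quasi-convex. We also show that, for an open, dense and prevalent set of integrable Hamiltonians, the stability exponents are at least $n^{-C}$, with $C$ an absolute constant. The previously known generic exponents were at best exponentially small in $n$. Both proofs start from the global normal form of Bambusi and Langella.

## 1. Results

Let $n\ge3$, let $B\subset\mathbb R^n$ be a closed ball with an open neighbourhood $U$, and consider
$$H(p,q)=h(p)+\varepsilon f(p,q),\qquad (p,q)\in U\times\mathbb T^n,\qquad \omega=\nabla h .$$
We assume that $h,f$ are Gevrey of some order $\gamma>1$: their derivatives of order $m$ are bounded by $C^{m+1}m!^\gamma$. We say that $h$ is *stable with exponents $(a,b)$* if, for every such $f$ and all small $\varepsilon$, every solution with $p(0)\in B$ satisfies
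$$|p(t)-p(0)|\le C\varepsilon^b\qquad\text{for }|t|\le\exp(c\,\varepsilon^{-a/\gamma}),$$
where $C,c>0$ depend on $h,f,\gamma$. For analytic $H$ every $\gamma>1$ is allowed, which gives the time $\exp(\varepsilon^{-a'})$ for every $a'<a$.

Write $P_V$ for the orthogonal projection onto $V$. The function $h$ is *steep* with indices $\alpha_1,\dots,\alpha_{n-1}\ge1$ if $\inf|\omega|>0$ and, uniformly in $p$, in the $j$-dimensional subspace $\Lambda\perp\omega(p)$, and in small $\xi>0$,
$$\max_{0\le\eta\le\xi}\ \min_{u\in\Lambda,\ |u|=\eta}|P_\Lambda\omega(p+u)|\ge c\,\xi^{\alpha_j}.$$

### Previous results

Nekhoroshev proved that steepness is generic [N1] (see also [Ba]) and that it implies exponential stability [N2].

For quasi-convex $h$ one has $a=b=1/(2n)$ [LN, P]. At the expense of $b$, the exponent $a$ can then be raised to essentially $1/(2(n-2))$, which is sharp [BM, ZZ].

For general steep analytic systems, the best known exponents are those of Guzzo, Chierchia and Benettin [GCB]:
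$$a_{\rm GCB}=\frac1{2n\,\alpha_1\cdots\alpha_{n-2}},\qquad b_{\rm GCB}=\frac{a_{\rm GCB}}{\alpha_{n-1}} .$$
They conjectured that $a_{\rm GCB}$ is optimal. The conjecture is restated in [BMM] and, in 2026, in [CDG]. Gevrey and Hölder versions of the steep theorem are in [BFN, BMM].

Suppose that $h$ is not quasi-convex. Then at some point $p$ there is a vector $v\ne0$ orthogonal to both $\omega(p)$ and $\nabla^2h(p)v$. Every subspace $\Lambda\ni v$ orthogonal to these two vectors satisfies $P_\Lambda\omega(p+\eta v)=O(\eta^2)$. Hence
$$\alpha_1,\dots,\alpha_{n-2}\ge2. \tag{1}$$
So $a_{\rm GCB}\le2^{1-n}/n$ on a nonempty open set of steep Hamiltonians. By a different method, Bounemoura and Niederman [BN] obtained $a=b=\frac13(2n)^{-3n}$ for prevalent $h$.

### New results

**Theorem 1.** Let $h$ be steep. Put
$$A_0=1,\qquad A_1=\frac{\alpha_1+1}2,\qquad A_j=\max(A_{j-1},\ \alpha_jA_{j-2})\quad(j\ge2).$$
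Then $h$ is stable with exponents
$$a=\frac1{2nA_{n-2}},\qquad b=\frac a{\alpha_{n-1}} .$$

Two consecutive indices are never multiplied in $A_j$. If all indices equal $\alpha$, the factor $\alpha^{n-2}$ is replaced by at most $\alpha^{\lfloor(n-1)/2\rfloor}$. For $n=3$ and $\alpha_1=2$, the exponent $1/12$ becomes $1/9$.

Under (1), induction gives $A_j\le(3/4)^j\alpha_1\cdots\alpha_j$. This disproves the conjecture:

**Corollary.** For every steep $h$ that is not quasi-convex, the exponents of Theorem 1 exceed $a_{\rm GCB}$ and $b_{\rm GCB}$ by a factor of at least $(4/3)^{n-2}$.

For generic $h$ the exponential loss disappears altogether. For a subspace $V\subset\mathbb R^n$, let $J^d(V)$ be the space of polynomials on $V$ with terms of degrees $2,\dots,d$ only. Let $j_V^dg(x)\in J^d(V)$ be the corresponding part of the Taylor expansion of $g|_{x+V}$ at $x$. We omit the subscript when $V=\mathbb R^n$.

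**Theorem 2.** There is an absolute constant $C_*$ with the following property. For each $n\ge3$ there are $D\le n^{C_*}$ and a closed semialgebraic set $\Sigma\subset J^D(\mathbb R^n)$, of codimension greater than $n$, such that every $h$ satisfying
$$j^Dh(p)\notin\Sigma\qquad\text{for all }p\in B \tag{2}$$
is stable with exponents $a=b=n^{-C_*}$.

Condition (2) is open in $C^D(B)$. For any $h$, it holds for $h+P$ for almost every $P\in J^D(\mathbb R^n)$. Indeed, $P\mapsto j^DP(p)$ is a linear automorphism, so the exceptional $P$ lie in a smooth image of $B\times\Sigma$.

We do not claim that the new exponents are optimal, and our constant $C_*$ is large.

### Method

Bambusi and Langella [BL] use smooth cutoffs of the small divisors to build a single normal form valid on the whole phase space. They trace the device to [DH], among others.

In §2 we make their normal form exponentially accurate. Each orbit then follows an exact solution of one differential inclusion, however often it changes resonance. This lets us study the path itself, on many subintervals and scales at once, without resonant blocks. Theorem 1 comes from examining a shortest subinterval that meets a spanning set of resonances. For Theorem 2 we show that a long path forces very many degeneracies on a single jet of $h$.

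We use standard facts on semialgebraic sets [BCR]: stability under projection, the elementary properties of dimension, and the bound on the number of connected components in terms of the degrees and the ambient dimension.

Constants $C,c$ may depend on $n,h,f,\gamma,B$, but not on $\varepsilon$ or on the Fourier cutoff $K$. After a Gevrey cutoff away from $B$, we assume that $h,f$ are globally defined and compactly supported in $p$.

## 2. The global normal form

Put $\rho=\sqrt\varepsilon$ and
$$R(x)=\{k\in\mathbb Z^n:\ 0<|k|\le K,\ |k\cdot\omega(x)|\le K\rho\}.$$
A $C^1$ path $x(t)$ is *admissible* if
$$\dot x(t)\in\operatorname{span}R(x(t))$$
and $h$ varies along it by at most $C_0\varepsilon$.

**Proposition 3.** There are $C_0,c>0$ such that, for all small $\varepsilon$ and large $K$, every solution satisfies $|p(t)-x(t)|\le\rho$ for $|t|\le\exp(cK^{1/\gamma})$, for some admissible path $x$.

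*Proof.* Set $p=\rho P$ and
$$\tilde H=\frac H{K\varepsilon}=\tilde h(P)+\lambda f(\rho P,q),\qquad \lambda=\frac1K,\qquad \phi_k=k\cdot\nabla\tilde h=\frac{k\cdot\omega(\rho P)}{K\rho}.$$
We use the bracket $\{F,G\}=\partial_qF\cdot\partial_PG-\partial_PF\cdot\partial_qG$, and first treat $\lambda$ as a formal variable.

**A Banach Lie algebra.** For a function $F(P,q)$ put
$$|F|_m=\max_{|\beta|=m}\sum_k\sup_P|(\partial^\beta F)_k(P)|,$$
where the subscript $k$ denotes a Fourier coefficient. For a formal series $F=\sum_{j\ge1}\lambda^jF^{(j)}$ put, in the spirit of [BK],
$$\|F\|=\sup_{j\ge1,\ m\ge0}\frac{|F^{(j)}|_m}{R^mS^j(j+m-1)!^\gamma}.$$
We claim that, with a constant independent of $S$,
$$\|\{F,G\}\|\le CR^2\|F\|\,\|G\|. \tag{3}$$
By Leibniz' rule, it suffices to bound, for fixed $j+l$ and $m$, the sum
$$\sum_{j,i}\binom mi\Big(\frac{u!\,v!}{(\nu-1)!}\Big)^\gamma,\qquad u=j+i,\quad v=l+m-i,\quad \nu=u+v .$$
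Let $\mu=\min(u,v)$. Since $\binom mi\le\binom{\nu-2}{u-1}$, each term is at most
$$\frac{uv}{\nu-1}\Big(\nu\Big/\binom\nu u\Big)^{\gamma-1}\le\mu\,(\mu2^{1-\mu})^{\gamma-1}.$$
Each value of $\mu$ occurs at most $2\mu$ times. The resulting series converges, which proves (3).

**The formal normal form.** Take an even Gevrey function $\chi$, supported in $[-\frac12,\frac12]$ and equal to $1$ near $0$. Define
$$\Pi F=\sum_{0<|k|\le K}(1-\chi(\phi_k))F_ke^{ik\cdot q},\qquad \Gamma F=\sum_{0<|k|\le K}\frac{1-\chi(\phi_k)}{i\phi_k}F_ke^{ik\cdot q}.$$
Both operators preserve real functions, and $\{\tilde h,\Gamma F\}=-\Pi F$.

The derivatives of $\phi_k$ of positive order obey Gevrey bounds uniformly in $k,K,\rho$. So the derivatives of order $i$ of both multipliers are at most $CR_0^i\,i!^\gamma$. Leibniz' rule and $\binom mi\le\binom{j+m-1}i^\gamma$ show that $\Pi$ and $\Gamma$ are uniformly bounded if $R\ge2R_0$. Fix $R$ so large that also $\|\lambda f\|\le C/S$.

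With $L=\{\cdot,\Gamma F\}$, consider the equation
$$F=e^L(\lambda f)-\sum_{l\ge2}\frac{L^{l-1}\Pi F}{l!}.$$
For a large fixed $S$, (3) shows that the right side is a contraction of the ball $\|F\|\le2\|\lambda f\|$. Its fixed point satisfies the formal identity
$$e^L\tilde H=\tilde h+(1-\Pi)F. \tag{4}$$

**Truncation.** Let $\bar F=\sum_{j\le N}\lambda^jF^{(j)}$ and $\bar L=\{\cdot,\Gamma\bar F\}$. Let $\lambda$ be complex, with $|\lambda|\le\lambda_N=c_1(N+2)^{-\gamma}$ and $c_1$ small. Since $(j+m-1)!\le2^{j+m-1}(j-1)!\,m!$, the functions $\lambda f,\bar F,\Pi\bar F,\Gamma\bar F$ satisfy
$$|\cdot|_m\le C|\lambda|(2^\gamma R)^m\,m!^\gamma. \tag{5}$$
Regard each of them as a series with a single term of order one, and apply (3). An iterated bracket of $l\le N+2$ of them has $C^1$ norm at most $(C|\lambda|)^l\,l!^\gamma\le2^{-l}$.

Now $\bar L^l\tilde H=\bar L^l(\lambda f)-\bar L^{l-1}\Pi\bar F$ for $l\ge1$. Therefore
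$$\sum_{l\le N}\frac{\bar L^l\tilde H}{l!}-\tilde h-(1-\Pi)\bar F$$
is a polynomial in $\lambda$ that is bounded in $C^1$ on $|\lambda|\le\lambda_N$. By (4) it has no terms of degree $\le N$. By Schwarz's lemma it is $O(2^{-N})$ for $|\lambda|\le\lambda_N/2$.

Set $\lambda=1/K$ and take the largest $N$ with $\lambda\le\lambda_N/2$. Let $\Phi$ be the time-one flow of $\Gamma\bar F$, which is $O(1/K)$-close to the identity in $C^1$. The Taylor remainder of order $N+1$ of $\tilde H$ along this flow is also $O(2^{-N})$ in $C^1$. By (5), the harmonics $|k|>K$ of $\bar F$ contribute $O(e^{-cK^{1/\gamma}})$ in $C^1$. Thus
$$\tilde H\circ\Phi=\tilde h+Z+\mathcal R,\qquad |Z|\le C/K,\qquad \|\mathcal R\|_{C^1}\le Ce^{-cK^{1/\gamma}}.$$
Here $Z$ has only harmonics $|k|\le K$, and $Z_k$ is supported in $\{|\phi_k|\le\frac12\}$ for $k\ne0$.

**The path.** Let $\tilde p$ be the new action, in the original units. Then $|\tilde p-p|\le C\rho/K$ and $\dot{\tilde p}=-K\varepsilon\,\partial_q(Z+\mathcal R)$. By conservation of energy, $h(\tilde p)$ varies by $O(\varepsilon)$. Integrating along the solution, define
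$$x(t)=\tilde p(0)-K\varepsilon\int_0^t\partial_qZ .$$
After decreasing $c$, we have $|x-\tilde p|\le\varepsilon$ for $|t|\le\exp(cK^{1/\gamma})$. Every harmonic $k$ that contributes to $\dot x$ satisfies $|k\cdot\omega(x)|\le K\rho/2+CK\varepsilon\le K\rho$. So $x$ is admissible. ∎

### Pieces

A *piece* $I$ is the restriction of an admissible path to a compact time interval. Its *span* $V(I)$ is the linear span of all the sets $R(x)$, $x\in I$. Its *rank* is $\dim V(I)$. A piece lies in an affine plane parallel to its span. We write $\operatorname{osc}_IF$ for the diameter of $F(I)$.

As in [P, GCB], we keep track of lattice volumes. For a rational subspace $V$ put
$$\kappa(V)=K^{\dim V}/\operatorname{covol}(V\cap\mathbb Z^n),\qquad \kappa(0)=1 .$$
Suppose $V=W+\mathbb Rk$, with $k\in\mathbb Z^n\setminus W$ and $|k|\le K$. Then $\kappa(V)\ge K\kappa(W)/\operatorname{dist}(k,W)\ge\kappa(W)$. The component of $\omega$ in $V\cap W^\perp$ has length at most $(|k\cdot\omega|+K|P_W\omega|)/\operatorname{dist}(k,W)$. Hence
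$$\frac{|P_V\omega|}{\kappa(V)}\le\frac{2|P_W\omega|+|k\cdot\omega|/K}{\kappa(W)}. \tag{6}$$
For $V=V(I)$, iteration gives $1\le\kappa(V)\le K^{\dim V}$ and
$$\max_I|P_V\omega|\le(2K)^n\big(\rho+\operatorname{osc}_IP_V\omega\big). \tag{7}$$

## 3. Proof of Theorem 1

By a stopping argument, it suffices to bound the diameter of pieces lying in a ball $B'$ of radius $\varepsilon^{b/2}$ centred in $B$. Choose a Taylor polynomial $g$ of $h$, of degree independent of $\varepsilon$, with $\|h-g\|_{C^1(B')}\le\varepsilon$.

Steepness has the following consequence. If $1\le j=\dim V\le n-1$ and $E\subset B'$ is a connected subset of a plane parallel to $V$, then
$$|P_V\omega|\le\sigma\text{ on }E\quad\Longrightarrow\quad\operatorname{diam}E\le C\sigma^{1/\alpha_j}. \tag{8}$$
To see this, we may assume that $\sigma$ is small. Fix $p\in E$, and take a rotation $O$ with $|O-\mathrm{Id}|\le C\sigma$ and $OV\perp\omega(p)$. Then $|P_{OV}\omega(p+Ou)|\le C\sigma$ whenever $p+u\in E$. Since $|u|$ takes every value in $[0,\frac12\operatorname{diam}E)$, steepness gives (8).

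Put $\Delta_{-1}=\rho$ and $\Delta_j=\rho^{1/A_j}$ for $j\ge0$. This sequence is nondecreasing.

**Lemma 4.** Let $I\subset B'$ be a piece with span $V$ and rank $j$.

1. If $j\ge1$, then $|P_V\omega|\le C\kappa(V)\Delta_{j-2}$ at some point of $I$.
2. If $j\le n-1$, then $\operatorname{diam}I\le C\kappa(V)\Delta_j$.

*Proof.* We use induction on $j$. A piece of rank $0$ is constant.

*Part 1.* There are finitely many $k$, and each is resonant on a closed set of times. So $I$ has a shortest time subinterval $[t_1,t_2]$ with span $V$. If $t_1=t_2$, iterate (6) starting from $W=0$.

Otherwise let $V_1,V_2,W$ be the spans over $[t_1,t_2)$, $(t_1,t_2]$ and $(t_1,t_2)$. Each is attained on a compact subinterval. By minimality, $V_1$ and $V_2$ are proper subspaces of $V$. Since $V_1+V_2=V$ and $W\subset V_1\cap V_2$,
$$\dim W\le j-2 .$$
Apply both parts of the induction hypothesis to compact intervals exhausting $(t_1,t_2)$. The diameter of $x([t_1,t_2])$ and the size of $P_W\omega$ on it are at most $C\kappa(W)\Delta_{j-2}$.

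Consequently every $k\in R(x(t_1))\cup R(x(t_2))$ satisfies $|k\cdot\omega(x(t_1))|\le CK\kappa(W)\Delta_{j-2}$. Adjoin such vectors to $W$ one at a time. By (6), part 1 holds at $x(t_1)$.

*Part 2, $j=1$.* The image of $I$ is a segment, say of length $\xi>0$. On it $\operatorname{osc}g\le C\varepsilon$. Markov's inequality for polynomials gives $|P_V\omega|\le C\varepsilon/\xi$ there. By (8), $\xi^{\alpha_1+1}\le C\varepsilon$, that is, $\xi\le C\Delta_1$.

*Part 2, $j\ge2$.* Put $\ell=C\kappa(V)\Delta_{j-1}$ and $\sigma=C\kappa(V)\Delta_{j-2}$, with $C$ large. By induction, every subpiece of diameter $\ell$ has span $V$. By part 1, it meets the set
$$E=\{x\in B'\cap(x_0+V):\ |P_V\nabla g(x)|\le\sigma\},$$
where $x_0\in I$. So either $\operatorname{diam}I\le\ell$, or $I$ lies within distance $\ell$ of $E$.

The semialgebraic set $E$ has a bounded number of components. By (8), each has diameter at most $C\sigma^{1/\alpha_j}$. Since $I$ is connected,
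$$\operatorname{diam}I\le C(\ell+\sigma^{1/\alpha_j}). \tag{9}$$
As $\kappa(V)\ge1$, this is at most $C\kappa(V)\Delta_j$. ∎

Choose $K$ so that $K^n\Delta_{n-2}$ is a small constant. Then $K=c\,\varepsilon^{-a}$. Since $\inf|\omega|>0$ near $B$, part 1 excludes rank $n$.

A piece of rank at most $n-2$ has diameter at most $C/K$. For rank $n-1$ we have $\ell,\sigma\le C/K$ in (9), so the diameter is at most $CK^{-1/\alpha_{n-1}}\le C\varepsilon^b$. Proposition 3 completes the proof. ∎

## 4. Algebraic lemmas

The norm of a polynomial is its supremum on the unit ball. In what follows, all degrees and numbers of points are bounded in terms of $n$.

A *test* is a semialgebraic subset of some $J^d(V)$. We freely pull tests back to larger subspaces and higher degrees. This preserves codimension and does not increase the distance from a jet to the test.

We repeatedly use the following count. The union of a semialgebraic family of sets of codimension at least $e$, indexed by $m$ parameters, has codimension at least $e-m$.

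**Lemma 5 (interpolation).** Let $z_0,\dots,z_{M-1}$ lie in the unit ball, at mutual distances at least $\delta$. Prescribe at each point a Taylor polynomial of order $d$ and norm at most $\eta$. These data are realised by one polynomial of degree less than $M(d+1)$ and norm at most $C\eta\,\delta^{-M(d+1)}$.

*Proof.* Let $p_i$ be the polynomial prescribed at $z_i$, and put
$$\chi_i(X)=\prod_{l\ne i}\Big(\frac{(X-z_l)\cdot(z_i-z_l)}{|z_i-z_l|^2}\Big)^{d+1}.$$
The Taylor polynomial of order $d$ of $p_i/\chi_i$ at $z_i$ has norm at most $C\eta\delta^{-d}$. Multiply it by $\chi_i$ and sum over $i$. ∎

**Lemma 6 (nested degenerate Hessians).** Let $0\ne U_1\subsetneq\dots\subsetneq U_{e^2}\subset V$. There is a test $A\subset J^2(V)$ of codimension at least $e$ with the following property. If a symmetric operator $S$ of bounded norm satisfies $|P_{U_i}Sv_i|\le\theta\le1$ for some unit vectors $v_i\in U_i$, then
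$$\operatorname{dist}(S,A)\le C\theta^{1/(2e+1)}.$$

*Proof.* Keep every $e$-th subspace and renumber. We get $0=U_0\subset U_1\subset\dots\subset U_e$, with dimension gaps at least $e$. Let $A$ consist of those $S$ for which one of the following holds:

- (a) for some $i$, there is a unit vector $v\in U_{i-1}$ with $P_{U_i}Sv=0$;
- (b) for every $i$, there is a unit vector $v_i\in U_i\setminus U_{i-1}$ with $P_{U_i}Sv_i=0$.

If $\varphi\cdot v=1$, the symmetric operator
$$E=u\varphi^T+\varphi u^T-(u\cdot v)\varphi\varphi^T$$
satisfies $Ev=u$. In case (a), take $\varphi=v$. This shows that the $\dim U_i$ linear conditions are independent, so (a) has codimension greater than $e$.

In case (b), take $v=v_i$ and $\varphi\perp U_{i-1}$ with $|\varphi|=1/\operatorname{dist}(v_i,U_{i-1})$. Then $E$ changes $P_{U_i}Sv_i$ arbitrarily and leaves the earlier conditions unchanged. So there are $\sum\dim U_i$ independent conditions and $\sum(\dim U_i-1)$ parameters. The codimension is at least $e$.

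Now put $\eta=\theta^{1/(2e+1)}$. If some $v_i$ is at distance less than $\eta$ from $U_{i-1}$, a correction of size $C\eta$ achieves (a). Otherwise, successive corrections for $i=1,\dots,e$ achieve (b). Their total size is at most $C\theta\eta^{-2e}=C\eta$. ∎

For a finite set $X$, let $\mathcal L(X)$ be the least $L$ such that, for each $x\in X$, some polynomial of degree at most $\#X$ and norm at most $L$ equals $1$ at $x$ and $0$ on $X\setminus\{x\}$.

A *$\theta$-chain* consists of distinct points $x_0,\dots,x_{M-1}$ near $B$, subspaces $W_1\supset\dots\supset W_{M-1}$, and indices $\pi(i)<i$, such that for every $i\ge1$
$$x_i-x_{\pi(i)}\in W_i,\qquad \mathcal L(x_0,\dots,x_i)\,\max_{l\le i}|P_{W_i}\omega(x_l)|\le\theta .$$

The next lemma multiplies the codimension of a test. The point is that the resonance conditions along a chain compensate for almost all the freedom in choosing its points.

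**Lemma 7 (amplification).** Fix $(W_i)$ and $\pi$. Let $V\subset W_{M-1}$, let $A\subset J^d(V)$ be a test of codimension at least $e$, and let $d'\ge M(d+1)$. There is a test $A'\subset J^{d'}(W_1)$, of codimension at least $M(e-2M)$ and independent of $h$, with the following property.

Suppose that a $\theta$-chain with these data has mutual distances in $[\delta,r]$, where $r\le1$, and that for all $i$
$$\operatorname{dist}(j_V^dh(x_i),A)\le\eta,\qquad |P_V\omega(x_i)|\le\eta,\qquad r^{d'-d}\le\eta .$$
Then
$$\operatorname{dist}\big(j^{d'}_{W_1}h(x_0),A'\big)\le C\big(\theta+\eta\,\delta^{-M(d+1)}\big).$$

*Proof.* Consider distinct points $z_0=0,z_1,\dots,z_{M-1}\in W_1$ with $z_i-z_{\pi(i)}\in W_i$. Put
$$Y=\operatorname{span}\{z_i\},\qquad \Psi=\operatorname{span}\{(1+z_i\cdot X)^M\}.$$
Both spaces have dimension at most $M$, and gradients of elements of $\Psi$ take values in $Y$. Let $A'$ consist of those $g\in J^{d'}(W_1)$ such that, for some such points,
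$$P_{W_i}\big(\nabla g(z_i)-\nabla g(0)\big)\in P_{W_i}Y\quad(i\ge1),\qquad j_V^dg(z_i)\in A+j_V^d\Psi(z_i)\quad(i\ge0). \tag{10}$$

*Codimension.* Fix the points. By Lemma 5, the vectors $\nabla g(z_i)$ for $i\ge1$ and the jets $j_V^dg(z_i)$ for $i\ge0$ can be prescribed independently. So (10) has codimension at least
$$\sum_{i\ge1}(\dim W_i-M)+M(e-M).$$
The points depend on $\sum\dim W_i$ parameters. This gives the stated bound.

*Distance.* Take $z_i=x_i-x_0$, and let $g$ be the full Taylor polynomial of order $d'$ of $h(x_0+\cdot)$ on $W_1$. At each $z_i$, the derivatives of $g$ up to order $d$ differ from those of $h$ by $O(\eta)$. We make two corrections to $g$.

Choose an orthonormal basis $(u_\nu)$ of $W_1\cap V^\perp$ containing a basis of each $W_i\cap V^\perp$. Let $i(\nu)$ be the largest $i$ with $u_\nu\in W_i$. The chain condition gives polynomials $\psi_\nu$ on $W_1$, of degree at most $M$ and norm $O(\theta)$, with
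$$\psi_\nu(z_l)=u_\nu\cdot\omega(x_l)\qquad\text{for }l\le i(\nu).$$
We may take $\psi_\nu\in\Psi$. Indeed, $(1+z\cdot X)^M$ is the reproducing kernel of an inner product on polynomials of degree at most $M$. Orthogonal projection onto $\Psi$ therefore preserves the values at all the $z_l$.

Put $q_1=\sum_\nu(u_\nu\cdot X)\psi_\nu$, which has norm $O(\theta)$. Since $u_\nu\cdot X$ is constant on planes parallel to $V$,
$$\nabla q_1(z_l)\in\sum_\nu\psi_\nu(z_l)u_\nu+Y,\qquad j_V^dq_1(z_l)\in j_V^d\Psi(z_l).$$

Next, Lemma 5 gives $q_2$ of norm $O(\eta\delta^{-M(d+1)})$ such that, for every $l$,
$$j_V^d(g-q_2)(z_l)\in A,\qquad \nabla(g-q_2)(z_l)=P_{W_1\cap V^\perp}\,\omega(x_l).$$
Then $P_{W_i}\nabla(g-q_1-q_2)(z_l)\in P_{W_i}Y$ for $l\le i$. So $g-q_1-q_2$ satisfies (10). Removing its affine part does not affect (10), and yields an element of $A'$ at the required distance. ∎

## 5. The structure of a long admissible path

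Let $T$ be an integer depending only on $n$, to be fixed in §6. Put
$$w=100n^6,\qquad r_t=K^{-w2^{T-t}}\quad(0\le t\le T),$$
and choose $K$ so that $r_0=\rho$. Thus $r_{t-1}=r_t^2$. From now on $t$ denotes a level rather than time.

A *tower of level $0$* is a piece of diameter $r_0$ with a marked point, its *root*. Its *type* is its span $V^0$.

A *tower of level $t\ge1$* is a piece of diameter $r=r_t$, with span $V^t$, together with:

- $s+1\ge2$ towers of level $t-1$ inside it, all of the same type, with roots $x_0,\dots,x_s$;
- spans of subpieces $W_j$, with $V^t\supset W_1\supsetneq\dots\supsetneq W_s\supset V^{t-1}$;
- integer powers $\sigma_1,\dots,\sigma_s\in[r^{3/2},1]$ of $K$.

For each $1\le j\le s$ we require:

- **(T1)** $x_j-x_0\in W_j$, and the roots are at mutual distances at least $r^{7/4}$.
- **(T2)** $|P_{W_j}\omega(x_l)|\le\sigma_j$ for $l\le j$.
- **(T3)** For each $l\le j$, some affine function of norm at most $r^{1/(5s^2)}/\sigma_j$ equals $1$ at $x_l$ and $0$ at the other points among $x_0,\dots,x_j$.

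The *root* of the tower is $x_0$, and its *comb* is $(x_0,\dots,x_s)$. Its *type* consists of $V^t$, $(W_j)$, $(\sigma_j)$ and the type of its subtowers. Note that $s\le n$.

**Lemma 8.** For large $K$, every piece of diameter $r_t$ near $B$ carries a tower of level $t$.

*Proof.* We use induction on $t$, the case $t=0$ being trivial. Put
$$r=r_t,\qquad Q=\lceil K^{n^2+1}\rceil,\qquad G=K^{2n^3}.$$
Then $G^{n+1}\le r^{-1/(20n^2)}$. A nested family of spans is determined by at most $n$ integer vectors of length at most $K$ and by a list of dimensions. So there are $O(K^{n^2})$ such families of bounded length.

**Step 1: a recursive construction.** Call $(I,n_0,\sigma_0,y_1)$ a *start* if:

- $I$ is a subpiece of rank less than $n_0\le n+1$;
- $\sigma_0\in(r^{3/2},1]$ is an integer power of $K$, and $|P_{V(I)}\omega|\le\sigma_0$ on $I$;
- $y_1$ is a Cartesian component of $x$ or of some $P_W\omega(x)$, and $\operatorname{osc}_Iy_1\ge K^{-n-2}\sigma_0$.

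We claim that each start yields, for some $m\ge1$:

- spans $V(I)\supset W_1\supsetneq\dots\supsetneq W_m$, of dimensions $n_j$;
- integer powers $\sigma_0\ge\sigma_1\ge\dots\ge\sigma_m=r^{3/2}$ of $K$;
- Cartesian components $y_j$ of $P_{W_{j-1}}\omega$, for $2\le j\le m$;
- roots $x_0,\dots,x_m$ of towers of level $t-1$ in $I$, of one type, with span contained in $W_m$.

These satisfy (T1) and (T2), and $x_0,x_j$ lie on a subpiece of $I$ with span $W_j$. Moreover, the numbers
$$\mu_{jl}=\frac{y_j(x_l)-y_j(x_0)}{K^{-n-2}\,\sigma_{j-1}\,G^{\,n_l-n_{j-1}+1}}\qquad(1\le j,l\le m)$$
satisfy
$$|\mu_{jj}|\ge\frac1{3Q},\qquad |\mu_{jl}|\le1\quad(l\ge j). \tag{11}$$

We prove the claim by induction on $n_0$. There are no starts with $n_0=1$. Put $\ell_i=K^{-n-2}\sigma_0G^{\,i-n_0+1}$. Let $n_1$ be the least $i$ for which some subpiece of $I$ of rank at most $i$ has $\operatorname{osc}y_1\ge\ell_i$. Then $1\le n_1<n_0$. Take such a subpiece $I'$ with oscillation exactly $\ell=\ell_{n_1}$, and put $W_1=V(I')$.

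By minimality,
$$\operatorname{osc}y_1<\ell_i\le\ell/G\quad\text{on every subpiece of }I\text{ of rank }i<n_1. \tag{12}$$
Choose $Q+1$ subpieces $I_\nu$ of $I'$ whose $y_1$-images have length $\ell/(3Q)$ and mutual distances at least $\ell/(3Q)$. By (12), each has span $W_1$, of dimension $n_1$. Their diameters and mutual distances are at least $r^{3/2}G^{-n-1}\ge r^{7/4}$.

For each $\nu$ put $\tau=\max_{I_\nu}|P_{W_1}\omega|$. Let $\sigma_1$ be the least integer power of $K$ that is at least $\max(\tau,r^{3/2})$. There are two cases.

*If $\sigma_1=r^{3/2}$,* choose a tower of level $t-1$ in $I_\nu$, call its root $x_0$, and stop.

*If $\sigma_1>r^{3/2}$,* then $\tau>r^{3/2}>2(2K)^n\rho$. By (7) and continuity, $I_\nu$ has a subpiece $J$ that contains a maximum point of $|P_{W_1}\omega|$ and satisfies
$$\operatorname{osc}_JP_{W_1}\omega=\frac{\tau}{2(2K)^n}.$$
By (7) again, $V(J)\ne W_1$. Some component $y_2$ of $P_{W_1}\omega$ has $\operatorname{osc}_Jy_2\ge K^{-n-2}\sigma_1$. So $(J,n_1,\sigma_1,y_2)$ is a start. Apply the claim to it, and number the resulting points $x_0,x_2,\dots,x_m$.

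For each $\nu$, record $\sigma_1$, the subsequent $W_j,\sigma_j,y_j$, and the tower type. There are $O(K^{n^2})\le Q$ possible records, so two indices $\nu\ne\nu'$ have the same one. Keep all the points obtained from $\nu$, and let $x_1$ be the point $x_0$ obtained from $\nu'$.

Properties (T1) and (T2) hold by construction. The first row of (11) follows from the choice of $I'$ and the $I_\nu$, and from (12). The other rows are inherited. This proves the claim.

Apply the claim to the given piece, with $n_0=n+1$, $\sigma_0=K^{n+1}r$, and a coordinate $y_1$ of oscillation at least $r/n$. This is a start by (7).

**Step 2: interpolation.** For $l<j$, (T2) gives $|\mu_{jl}|\le2K^{n+2}/G$. Replace each $y_j$ by its affine Taylor polynomial at $x_0$. The error in $y_j$ is $O(r^2)$, so each $\mu_{jl}$ changes by at most $1/G$.

Since $Q^nK^{n+2}=o(G)$, (11) shows that every leading principal minor of $(\mu_{jl})$ has modulus at least $cQ^{-n}$. The corresponding inverse matrices therefore have entries $O(Q^n)$.

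Undoing the normalisation, we obtain affine Lagrange functions for $\{x_0,\dots,x_j\}$ of norm at most
$$\frac{CQ^nK^{n+2}G^{n-1}}{\sigma_{j-1}}\le\frac{G^{n+1}}{\sigma_{j-1}} .$$

**Step 3: selection.** Write $\sigma_j/\sigma_{j-1}=r^{\beta_j}$. Then $\beta_j\ge0$ and $\sum\beta_j\ge\frac12$. Since $\sum_{s\ge1}1/(4s^2)<\frac12$, there is $s\ge1$ such that $s$ of the indices satisfy $\beta_j\ge1/(4s^2)$. Keep these indices and $x_0$. For them,
$$\frac{G^{n+1}}{\sigma_{j-1}}\le\frac{r^{1/(4s^2)-1/(20n^2)}}{\sigma_j}\le\frac{r^{1/(5s^2)}}{\sigma_j}.$$
This is (T3). ∎

## 6. Proof of Theorem 2

Suppose that an admissible path starting within $\rho$ of $B$ reaches diameter $r_T$. Fix a tower of level $T$ on its initial piece of that diameter. All its subtowers of level $t$ have the same type. Write $s_t$ and $W_j^t$ for their data.

### 6.1 Three consequences of the definition

First, at the root $x_0$ of a subtower of level $t$, (7) gives
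$$|P_{V^t}\omega(x_0)|\le r_t^{1/2}. \tag{13}$$

Second, (T3) implies $|x_j-x_0|\ge\sigma_jr_t^{-1/(5s_t^2)}$. Let $v_j\in W_j^t$ be the unit vector in the direction of $x_j-x_0$. By (T2) and Taylor's formula,
$$|P_{W_j^t}\nabla^2h(x_0)v_j|\le Cr_t^{1/(5s_t^2)}. \tag{14}$$

Third, the root of a tower is also the root of a subtower of each lower level. So we can *expand* a root along any set of levels: from the highest level to the lowest, replace each point by the comb of its subtower of that level. Two points that separate at level $u$ end up at distance at least
$$r_u^{7/4}-2r_{u-1}\ge r_u^2 . \tag{15}$$

Consider the following statement.

> $\mathsf S(t,e,d)$: there is a test $A\subset J^d(V^t)$ of codimension at least $e$ such that $\operatorname{dist}(j^d_{V^t}h(x),A)\le r_t$ at the root $x$ of every subtower of level $t$.

We prove it, with explicitly constructed tests, for increasing values of $e$. An error $Cr_u^{1/N}$ is at most $r_{u+\lceil\log_2(2N)\rceil}$ for large $K$. So a loss in accuracy can be absorbed by moving up a few levels. Below, the constants in $O(\log\,\cdot)$ are absolute.

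### 6.2 The initial test

We show that $\mathsf S(t,16,d)$ holds for some $t=O(\log n)$ and $d\le2^{12}$. Put $t_*=13\cdot256$.

*Suppose that $V^t=V^{t+12}=V$ for some $t\le t_*$.* Expand a root $x_0$ of level $t+12$ along the levels $t+8,\dots,t+12$. This gives at least $32$ points. Keep $17$ of them, including $x_0$.

They lie in $x_0+V$, and by (15) their mutual distances are at least $\delta=r_{t+7}$. At these points $|P_V\omega|\le r_t^{1/2}=\delta^{64}$, and the values of $h$ differ by $O(\varepsilon)$.

Take the Taylor polynomial of $h|_{x_0+V}-h(x_0)$ of order $d=2^{12}$. Its $C^1$ error at these points is $O(r_t)$. By Lemma 5, a correction of norm $O(\delta^{64-34})$ makes its value and gradient vanish at all $17$ points.

Let $A$ consist of those $g\in J^d(V)$ that vanish, together with their gradient, at $16$ distinct nonzero points. There are $16(\dim V+1)$ independent conditions and $16\dim V$ parameters. So $\operatorname{codim}A\ge16$, and $\mathsf S(t+12,16,d)$ holds.

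*Otherwise* the $256$ subspaces $W_1^{13i}$, $1\le i\le256$, increase strictly. Apply Lemma 6 and (14) at each root of level $t_*$. This gives a test of codimension at least $16$ with error $Cr_{t_*}^{1/(165n^2)}$. So $\mathsf S(t,16,2)$ holds for some $t=O(\log n)$.

### 6.3 The inductive step

Assume $\mathsf S(t,e,d)$, where $e\ge16$ is a power of two. We prove $\mathsf S(t',e',d')$, where $e'$ is a power of two and
$$e^{5/4}\le e'\le\max(e^2,n),\qquad \log d'\le\log d+O(\log e'),\qquad t'\le t+\log_2d+O(\log e'). \tag{16}$$
Put
$$M=e/4,\qquad t_1=t+\lceil\log_2(8M(d+1))\rceil,\qquad t_2=t_1+30\log_2e .$$

**Case A: some level $u\in[t_1,t_2]$ has $s_u\ge e^4$.** Let $e'$ be the largest power of two with $e'^2\le s_u$. Then $e'\ge e^2$ and $s_u<4e'^2$. Apply Lemma 6 and (14) to the subspaces $W_j^u$. This gives $\mathsf S(t',e',2)$ with $t'=u+O(\log e')$.

**Case B: $s_u<e^4$ for all $u\in[t_1,t_2]$.** To each such level attach the interval with centre $u$ and radius $5\log_2(s_u+1)$. These intervals cover $[t_1,t_2]$. By the finite Vitali covering lemma, a disjoint subfamily has total length at least $(t_2-t_1)/3$.

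Let its centres be $u_1<\dots<u_q$, and put $b_l=s_{u_l}+1\ge2$. Then
$$b_1\cdots b_q\ge e,\qquad 2^{u_{l'}-u_l}\ge(b_l\cdots b_{l'})^5\quad(l<l'). \tag{17}$$

Expand a root $x_0$ of level $t_2$ along $u_1,\dots,u_q$. List $x_0$ first. Order the other points by decreasing level of creation and, within a level, by increasing index $j$ in their comb. To a point created with index $j$ at level $u_l$ assign the subspace $W_j^{u_l}$, and let $\pi$ point to the root of its comb. The assigned subspaces are nonincreasing, and these data can be chosen to depend only on the type.

We check that this is a $\theta$-chain with
$$\theta=r_{t_2}^{1/(10e^8)} .$$
Let $X$ be an initial segment whose last point has index $j$ and level $u_l$. Write $s=s_{u_l}$. By (T2), $|P_{W_j^{u_l}}\omega|\le\sigma_j$ on $X$.

For $x\in X$, take the affine function given by (T3) in its comb of level $u_l$. For each $x'\in X$ in another comb, multiply it by the affine function
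$$z\longmapsto\frac{(z-x')\cdot(x-x')}{|x-x'|^2}.$$
At most $b_l\cdots b_{l'}$ of these points $x'$ separate from $x$ at level $u_{l'}$. By (15),
$$\sigma_j\,\mathcal L(X)\le C\,r_{u_l}^{1/(5s^2)}\prod_{l'>l}r_{u_{l'}}^{-2b_l\cdots b_{l'}} .$$
By (17), the product is at most $r_{u_l}^{-\zeta}$, where
$$\zeta=2\sum_{l'>l}(b_l\cdots b_{l'})^{-4}\le\frac2{15\,b_l^4}\le\frac1{30s^2}.$$
Hence $\sigma_j\mathcal L(X)\le r_{u_l}^{1/(10s^2)}\le\theta$, as required.

Keep the first $M$ points of the chain. They are roots of subtowers of level $t$. By $\mathsf S(t,e,d)$ and (13), Lemma 7 applies with
$$V=V^t,\qquad \eta=r_t^{1/2},\qquad \delta=r_{t_1}^2,\qquad r=r_{t_2},\qquad d'=d+2^{t_2-t}.$$
The choice of $t_1$ gives $\eta\delta^{-M(d+1)}\le r_t^{1/4}\le\theta$. We obtain a test of codimension at least
$$e'=M(e-2M)=e^2/8\ge e^{5/4},$$
with error $C\theta$. So $\mathsf S(t',e',d')$ holds with $t'=t_2+O(\log e)$. This proves (16).

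### 6.4 Conclusion

Start from §6.2 and iterate §6.3 until $e\ge n^2$ for the first time. At that point $e\le n^4$.

Along the iteration $\log e$ grows at least geometrically. So the sum of its values up to any stage is bounded by an absolute constant times its current value. By (16), $\log d=O(\log e)$ at every stage, and the final level is $O(\log n)$.

These bounds do not depend on $T$. We can therefore fix $T=O(\log n)$ large enough for the whole iteration, and $D=n^{O(1)}$ bounding every degree used.

We now define $\Sigma$. Each test above is built by the constructions of §6.2 and Lemmas 6 and 7. Their only inputs are the subspaces of one flag and integers bounded in terms of $n$. They do not depend on $h$ or $K$, and they commute with orthogonal maps.

For the standard complete flag there are thus finitely many such tests. Keep those of codimension at least $n^2$ and pull them back to $J^D(\mathbb R^n)$. Let $\Sigma$ be the closure of the union of their orbits under the orthogonal group. This set is semialgebraic, depends only on $n$, and satisfies
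$$\operatorname{codim}\Sigma\ge n^2-\frac{n(n-1)}2>n .$$

We have shown that, if an admissible path starting within $\rho$ of $B$ reaches diameter $r_T$, then
$$\operatorname{dist}(j^Dh(x),\Sigma)\le r_T$$
at some point $x$ within $r_T+\rho$ of $B$. By (2) and compactness, this is impossible for small $\varepsilon$.

Finally, $r_0=\rho$ means that
$$K=\varepsilon^{-a},\qquad a=\frac1{w\,2^{T+1}}\ge n^{-C_*}$$
for an absolute constant $C_*$. Proposition 3 gives
$$|p(t)-p(0)|\le r_T+2\rho\le3\varepsilon^a\qquad\text{for }|t|\le\exp(c\,\varepsilon^{-a/\gamma}).$$
This proves Theorem 2. ∎
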